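\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),itemsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\FF}{\mathbb F}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fm}{\mathfrak m}
\newcommand{\fP}{\mathfrak P}\newcommand{\fg}{\mathfrak g}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}\newcommand{\ovl}{\overline}
\newcommand{\rbar}{\ovl r}\newcommand{\rhobar}{\ovl\rho}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Sp}{Sp}
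\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GSpin}{GSpin}\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Conv}{Conv}\DeclareMathOperator{\simil}{sim}\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\rk}{rk}

\title{On the weight part of Serre's conjecture for $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider a totally real field $F$ in which $p$ is unramified, and a representation $\rbar:G_F\to\GSp_{2n}(\ovl\FF_p)$ which is modular for a definite special orthogonal group in $2n+1$ variables. Suppose that $\rbar$ has large image, and that it is tame and sufficiently generic above $p$. We prove that the Serre weights in which $\rbar$ is modular are exactly those predicted by Gee, Herzig and Savitt. The rank $n$ and the tame level are arbitrary, and genericity only means being far from the walls of an alcove.
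\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. The weight part of Serre's conjecture asks for the set of weights in which a given mod $p$ Galois representation is modular. When the representation is tame and generic at $p$, an explicit answer was conjectured by Herzig \cite{Her09} for $\GL_n$, and by Gee, Herzig and Savitt \cite{GHS18} for general unramified groups. In unbounded rank, the modularity of all the predicted weights has been proved only for groups of type $A$. This article treats type $B$.

Here is the global setting. Let $F$ be a totally real field in which $p$ is unramified, let $n\geq1$ and put $N=2n$. Let $G$ be the special orthogonal group of a totally definite quadratic space of dimension $2n+1$ over $F$. We assume that $G$ is split above $p$, and put $K=\SO_{2n+1}(\cO_F\otimes\ZZ_p)$ and $\Gamma=\SO_{2n+1}(\cO_F/p)$. A \textbf{Serre weight} is an irreducible representation of $\Gamma$ over a large finite field $\FF$ of characteristic $p$. For a compact open subgroup $U^p\subseteq G(\mathbb A_F^{\infty,p})$ and a $K$-module $\sigma$, put
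\[
S(U^p,\sigma)=\{f:G(F)\backslash G(\mathbb A_F^\infty)/U^p\to\sigma\ :\ f(gk)=k^{-1}f(g)\text{ for all }k\in K\}.
\]
A continuous representation $\rbar:G_F\to\GSp_N(\FF)$ with multiplier $\ovl\varepsilon^{N-1}$ determines a maximal ideal $\fm$ of the unramified Hecke algebra. Let $W(\rbar,U^p)$ be the set of Serre weights $\sigma$ with $S(U^p,\sigma)_\fm\neq0$. Write $\rhobar=(\rbar|_{G_{F_\fp}})_{\fp\mid p}$. Our hypotheses are:
\begin{enumerate}
\item the group $H=\rbar(G_{F(\zeta_p)})$ acts absolutely irreducibly on $\FF^N$;
\item every nonzero $H$-submodule of $\mathfrak{sp}_N(\ovl\FF_p)$ contains a nonzero vector fixed by an element of $H$ with $N$ distinct eigenvalues;
\item $\rhobar$ is tame and $\delta$-generic, in the sense of \S\ref{sec:pre}.
\end{enumerate}
For the primes $p$ allowed by (iii), conditions (i) and (ii) hold as soon as the image of $\rbar$ contains $\Sp_N(\FF_p)$. Let $W^?(\rhobar)$ be the set of weights predicted in \cite{GHS18}, which is recalled in \eqref{eq:W?}.

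\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
There is an integer $\delta$, depending only on $n$, with the following property. If $\rbar$ satisfies {\rm(i)--(iii)} and $W(\rbar,U^p)$ is nonempty, then $W(\rbar,U^p)=W^?(\rhobar)$.
\end{theorem}

For definite unitary groups, the corresponding theorem is due to Le, Le Hung, Levin and Morra \cite{LLHLM23}, under a genericity condition given by an inexplicit polynomial. The case of $\GSp_4\cong\GSpin_5$, which corresponds to $n=2$, is treated by Lee \cite{Lee23} and by Le, Le Hung and Lee \cite{LLHL25}. For general unramified groups, Feng and Le Hung \cite{FLH} construct Breuil--M\'ezard cycles by local methods, and Bhatt, Gee and Kisin \cite{BGK} prove a weight elimination theorem. What is new here is that every predicted weight is modular, for all $n\geq3$. We do not assume that $\rbar$ has an ordinary or potentially diagonalizable automorphic lift.

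To attach Galois representations to automorphic forms on $G$ we use the endoscopic classification \cite{Art13,Tai19,Ish24}. Theorem \ref{thm:intro} therefore inherits the standing hypothesis of that theory, the twisted weighted fundamental lemma (see \cite{AGIKMS}). The classification is not used before \S\ref{sec:global}.

The proof has three parts. First, we show that the relevant symplectic potentially crystalline deformation rings are domains, and are modelled on degenerations of the flag variety. Here we build on the local models and Kisin modules of \cite{LLHLM23}, which were adapted to $\GSp_4$ in \cite{Lee23}. We replace Elkik approximation and spreading out by two direct arguments, so that no polynomial condition appears. Second, patching attaches a cycle to each Serre weight, as in \cite{GK14}, and we take its equivariant multiplicity at the point $\rhobar$. The computation of such cycles by specialization and torus localization follows an idea of \cite{FLH}. The result is a linear form on the Grothendieck group of $\Gamma$, and one auxiliary Hodge--Tate weight shows that it is nonzero. Third, we determine this linear form. Up to a common factor and signs, its values on $W^?(\rhobar)$ are values at $1$ of Kazhdan--Lusztig polynomials, so they are nonzero.

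\subsection*{Organization of the article}

Section \ref{sec:pre} collects facts on Serre weights and Deligne--Lusztig representations. Local models are studied in \S\ref{sec:models} and related to Kisin modules in \S\ref{sec:kisin}. The consequences for deformation rings are drawn in \S\ref{sec:def}. Section \ref{sec:crit} contains the representation-theoretic criterion, and Theorem \ref{thm:intro} is proved in \S\ref{sec:global}.

\subsection*{Notation}

The coefficient field $E/\QQ_p$ is finite and large enough; in particular it contains an $N$-th root of $-p$. Its ring of integers is $\cO$, with uniformizer $\varpi$ and residue field $\FF$. We fix an isomorphism $\ovl E\cong\mathbb C$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$. Let $S_p$ be the set of places of $F$ above $p$, and put
\[
\cJ=\operatorname{Hom}(F,E),\qquad d=n^2|\cJ|,\qquad b=|S_p|\dim\Sp_N .
\]
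Matrices are $\cJ$-tuples of matrices, and local Galois representations are $S_p$-tuples of representations. A prime on a matrix denotes $d/dv$.

\section{Preliminaries}\label{sec:pre}

This section fixes the combinatorial language and lists the known results from representation theory that we need. The conventions are those of \cite[\S\S9--10]{GHS18} and \cite[\S2]{LLHLM23}.

Let $\wh G=\GSp_N^\cJ$, defined by an antidiagonal alternating matrix $J$. Let $\wh T$ be its diagonal torus, $T_0=\wh T\cap\Sp_N^\cJ$, and $W\subseteq S_N^\cJ$ its Weyl group. We lift each $u\in W$ to a signed permutation matrix $\dot u\in\Sp_N^\cJ$. The lattice $X=X_*(\wh T)$ consists of the $\xi\in(\ZZ^N)^\cJ$ for which $\simil(\xi)_j=\xi_{j,i}+\xi_{j,N+1-i}$ is independent of $i$. It is the character lattice of $\mathbf G=\operatorname{Res}_{(\cO_F/p)/\FF_p}\GSpin_{2n+1}$, with root lattice $Q=\ker(\simil)$. The group $\Gamma$ is the quotient of $\mathbf G(\FF_p)$ by its centre. Frobenius acts on $\cJ$-tuples by a shift $\pi$. Put
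\[
\eta=(N-1,\dots,1,0)_j,\qquad\eta^-=(0,1,\dots,N-1)_j,\qquad\kappa=\eta-\eta^-\in Q .
\]
For dominant $\xi\in Q$, let $V(\xi)$ be the algebraic representation of $K$ over $E$ with highest weight $\xi$. Let $m(\xi)$ be the multiplicity of the weight $\xi$ in $V(\kappa)$. It is positive exactly when $\xi\in Q\cap\Conv(W\kappa)$.

The coroots of $\mathbf G$ are the forms $\xi\mapsto\xi_{j,i}-\xi_{j,l}$ with $i\neq l$. Let $\|\xi\|$ be the largest of their values on $\xi$. We call $\xi$ \textbf{$k$-generic} if all these values are at distance more than $k$ from $p\ZZ$. Let $C_k$ be the set of $k$-generic dominant $\xi$ with $\|\xi\|<p$.

Let $\wt W=X\rtimes W$, with the Bruhat order $\leq$ and the order $\uparrow$ defined by the dominant base alcove. Let $\wt W^+$, resp.\ $\wt W_1$, consist of the elements which send this alcove to a dominant, resp.\ restricted, alcove. The dot action is $t_\xi u\cdot\lambda=p\xi+u(\lambda+\eta)-\eta$. We put $\Adm(\lambda)=\{\wt x:\wt x\leq t_{u\lambda}\text{ for some }u\in W\}$ and $(t_\xi u)^*=u^{-1}t_\xi$.

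For $p$-restricted $\lambda\in X$, let $F(\lambda)$ be the restriction to $\mathbf G(\FF_p)$ of the simple module $L(\lambda)$. It is called $k$-generic if $\lambda+\eta$ is. The Serre weights are the $F(\lambda)$ with $\simil(\lambda)\in(p-\pi)\ZZ^\cJ$. For $\wt x\in\wt W_1$ and $\omega\in C_0$ put
\[
F_{\wt x,\omega}=F\big(\pi^{-1}(\wt x)\cdot(\omega-\eta)\big).
\]
Every $k$-generic Serre weight $F(\lambda)$ has this form with
\begin{equation}\label{eq:pres}
\omega\in C_k,\qquad\omega-\wt x^{-1}(\eta)\in Q .
\end{equation}
Indeed, $\wt x$ is determined by $\lambda$ up to the stabilizer of the base alcove, so we can arrange that $(p\pi^{-1}-1)\simil(\wt x(0))=\simil(\lambda)$.

A pair $(s,\mu)\in W\times X$ determines a maximal torus $T_s$ of $\mathbf G$, a character $\theta_{s,\mu}$ of $T_s(\FF_p)$, a Deligne--Lusztig virtual representation $R_s(\mu)$ of positive dimension, and a tame inertial type $\tau(s,\mu)$ with values in $\GSp_N$ \cite[\S9.2]{GHS18}. The map $\mu\mapsto\theta_{s,\mu}$ identifies the character group of $T_s(\FF_p)$ with $X/(p-s\pi)X$. A bar denotes reduction modulo $\varpi$.

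\medskip\noindent\textbf{Constants.} We fix an integer $c\geq10N$, depending only on $n$, for which the quoted Propositions \ref{prop:rep} and \ref{prop:kisin} hold. A pair $(s,\mu)$ is \textbf{good} if $\mu\in C_{10c}\cap Q$. We fix $\delta\geq20c$, depending only on $n$, such that Lusztig's character formula holds in type $B_n$ for all restricted weights when $p>\delta$ (see \cite{AJS94} and \cite[II.8.22]{Jan03}). Hypothesis (iii) of the introduction means that
\[
\rhobar|_I\cong\ovl\tau(w,\nu)\quad\text{with }w\in W,\ \nu\in C_\delta\cap(\eta+Q).
\]
This forces $p>\delta$. The condition $\nu\in\eta+Q$ is a normalization allowed by the multiplier of $\rbar$. We keep $w$ and $\nu$ fixed. By \cite[Prop.~10.1.13]{GHS18}, the predicted weights are the $F(\lambda)$ such that $\rhobar|_I\cong\ovl\tau(w',\lambda'+\eta)$ for some $w'\in W$ and some dominant $\lambda'\uparrow\lambda$. In other words,
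\begin{equation}\label{eq:W?}
W^?(\rhobar)=\big\{F(\lambda):u(\lambda'+\eta)\in\nu+(p-w\pi)X\text{ for some }u\in W\text{ and dominant }\lambda'\uparrow\lambda\big\}.
\end{equation}
All these weights are $(\delta-c)$-generic.

\begin{proposition}\label{prop:rep}
\begin{enumerate}
\item The $R_s(\mu)$ with $(s,\mu)$ good are pairwise non-isomorphic irreducible representations of $\Gamma$, and $\ovl{R_s(\mu)\otimes V(\kappa)}=\sum_\xi m(\xi)\ovl{R_s(\mu+\xi)}$.
\item There is a finite multiset $\mathcal D$ of pairs $(\wt x,\xi)\in\wt W_1\times X$ with $\|\xi\|\leq c$ such that
\[
\ovl{R_s(\mu)}=\sum_{(\wt x,\xi)\in\mathcal D}F_{\wt x,\mu+s\xi}\qquad\text{for all good }(s,\mu).
\]
For every $\wt x\in\wt W_1$, the weight $F_{\wt x,\mu+s\wt x^{-1}(\eta)}$ occurs in this sum.
\item If an $11c$-generic Serre weight has nonzero coefficient in the reduction of a Deligne--Lusztig character of $\Gamma$, then this character is $R_s(\mu)$ for a good pair $(s,\mu)$.
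\item If $\wt x\in\wt W_1$, $\wt y\in\wt W^+$ and $\wt x^{-1}t_\eta\wt y\in\Adm(\eta)$, then $\wt y\uparrow\wt x$.
\item If $\lambda$ is restricted and $\lambda+\eta$ is $0$-generic, then $\operatorname{ch}L(\lambda)=\sum a_{\lambda',\lambda}\chi(\lambda')$, where $\lambda'$ runs over the dominant weights with $\lambda'\uparrow\lambda$ and $\chi$ is the Weyl character. Every $a_{\lambda',\lambda}$ is nonzero.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), see \cite[\S2.3]{LLHLM23}; the identity follows from the character formula \cite[Thm.~4.2]{DL76}. Parts (ii) and (iii) are Jantzen's generic decomposition pattern and its converse, both consequences of his formula for the reduction of an arbitrary $R_s(\mu)$ and of the linkage principle. See \cite{Jan81}, \cite[\S5]{Her09}, \cite[\S10.1]{GHS18}, \cite[\S2.3]{LLHLM23} and \cite{LLHLM24}. Part (iv) is contained in \cite[Prop.~2.1.6]{LLHLM23}.

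For (v), the orders $\uparrow$ and $\leq$ agree on dominant alcoves \cite{Wan87}. So Lusztig's formula gives $a_{\lambda',\lambda}=\pm P_{x,y}(1)$ for a pair $x\leq y$. Such a Kazhdan--Lusztig polynomial has constant term $1$ and nonnegative coefficients.
\end{proof}

\section{Local models}\label{sec:models}

We now study the symplectic analogues of the local models of \cite[\S\S3--4]{LLHLM23}. In \S\S\ref{sec:models}--\ref{sec:def}, the letter $\lambda$ denotes $\eta$ or $\eta+\kappa$.

For an $\cO[t]$-algebra $R$ put $z=v-t$. Let $L\mathcal G(R)=\wh G(R(\!(z)\!))$, and let $L^+\mathcal G(R)\subseteq\wh G(R[\![z]\!])$ consist of the matrices which are upper triangular modulo $v$. The quotient $\Gr=L^+\mathcal G\backslash L\mathcal G$ is ind-projective over $\cO[t]$, and is closed in its analogue for $\GL_N^\cJ$ \cite{PZ13}. Where $t$ is invertible, it is the affine Grassmannian. Its fibre at $(\varpi,t)$ is the affine flag variety $\Fl=\cI\backslash L\wh G$, where $\cI$ is the Iwahori subgroup. The torus $\wh T$ acts by right translation. Its fixed points in $\Fl$ are the elements $\wt z=ut_\xi\in\wt W$, represented by $\dot uv^\xi$.

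For $\wt z=ut_\xi$, let $\cU(\wt z)(R)$ be the set of matrices
\begin{equation}\label{eq:chart}
y\,\dot u\,z^\xi,\qquad y\in\GL_N(R[z^{-1}])^\cJ,
\end{equation}
such that $y$ is lower unipotent modulo $z^{-1}$ and $y\dot u$ is upper triangular modulo $v/z$. By \cite[\S3.2]{LLHLM23}, $\cU(\wt z)$ is an ind-affine open subfunctor of the Grassmannian for $\GL_N^\cJ$. Its fibre at $(\varpi,t)$ is $L^{--}\wt z$, where $L^{--}$ is the group of $y\in\GL_N(R[v^{-1}])^\cJ$ which are lower unipotent modulo $v^{-1}$.

Let $a\in Q\otimes\ZZ_p$ be congruent modulo $p$ to a $2c$-generic element. We view it as a diagonal matrix. Let $\mathcal B$ be the flag variety of $\wh G$, which has dimension $d$. Over $\cO[t^{\pm1}]$, the formula
\[
g\longmapsto z^\lambda\,g\,(1+z/t)^{-a}\qquad(g\in\wh G)
\]
defines a $\wh T$-equivariant closed immersion of $\mathcal B$ into $\Gr$. Let $\mathcal M(\lambda,a)$ be the closure of its image over $\cO[t]$. Let $M(\lambda,a)$ be the $\cO$-flat part of the fibre at $t=-p$, and let $\ovl M(\lambda,a)\subseteq\Fl$ be the special fibre of $M(\lambda,a)$. It has pure dimension $d$. Since $M(\lambda,a)$ lies in the Pappas--Zhu local model, \cite[Thm.~9.3]{PZ13} gives
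\begin{equation}\label{eq:adm}
\ovl M(\lambda,a)\subseteq\bigcup_{\wt z\in\Adm(\lambda)^*}\cI\backslash\cI\wt z\cI .
\end{equation}
The matrices $A=z^\lambda g(1+z/t)^{-a}$ satisfy $vA'A^{-1}+AaA^{-1}=\lambda v/z$. Hence $\mathcal M(\lambda,a)$ satisfies the closed condition
\begin{equation}\label{eq:nabla}
z\,(vA'A^{-1}+AaA^{-1})\in\Lie L^+\mathcal G .
\end{equation}
Let $\Fl^a\subseteq\Fl$ be the reduced locus where \eqref{eq:nabla} holds and $v^cA^{\pm1}$ have no pole. It contains every point of $\mathcal M(\lambda,a)$ above $(\varpi,t)$. The next lemma is the analogue of \cite[Thm.~4.2.4]{LLHLM23}.

\begin{lemma}\label{lem:cells}
A nonempty intersection of $\Fl^a$ with a cell $\cI\backslash\cI\wt z\cI$ is an affine space of dimension at most $d$. The torus $\wh T$ acts on it linearly, with origin $\wt z$ and with nonzero weights.
\end{lemma}

\begin{proof}
The cell is $\wt zU_{\wt z}$, where $U_{\wt z}=\cI\cap\wt z^{-1}L^{--}\wt z$. This group is a product of affine root groups, with root vectors $v^kE_\alpha$ where $0\leq k\leq2c$. The map
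\[
\Theta:U_{\wt z}\to\Lie U_{\wt z},\qquad\Theta(g)=vg'g^{-1}+gag^{-1}-a,
\]
is $\wh T$-equivariant and satisfies $\Theta(g_1g_2)=\Theta(g_1)+\Ad(g_1)\Theta(g_2)$. On the root group of $v^kE_\alpha$ it is multiplication by $k-\alpha(a)\neq0$. Filtering by the height of affine roots, we see that $\Theta$ is an isomorphism of varieties.

The point $\wt zg$ satisfies \eqref{eq:nabla} if and only if $\Ad(\wt z)\Theta(g)\in v^{-1}\Lie\cI$. This is a linear condition on $\Theta(g)$. The root vectors in $\Lie L^{--}\cap v^{-1}\Lie\cI$ are $E_{-\alpha}$ and $v^{-1}E_\alpha$, for the $d$ positive roots $\alpha$ of $\wh G$. For a given $\alpha$ they cannot both lie in $\Ad(\wt z)\Lie\cI$, because their bracket does not.
\end{proof}

So the $d$-dimensional irreducible subvarieties of $\Fl^a$ are the closures $Z_{\wt z}$ of those cells of Lemma \ref{lem:cells} which have dimension $d$.

Let $Z$ be a $\wh T$-variety with finitely many fixed points, all rational. Let $\mathcal K$ be the fraction field of $\operatorname{Sym}(X^*(\wh T)_\QQ)$. By the localization theorem \cite{EG98}, the fixed points form a basis of the localized equivariant Chow group of $Z$. So we can write $[Z]=\sum_xe_x(Z)[x]$ with $e_x(Z)\in\mathcal K$. The \textbf{equivariant multiplicity} $e_x(Z)$ depends only on an invariant open neighbourhood of $x$. We put $e_x(Z)=0$ for $x\notin Z$, and extend $e_x$ linearly to cycles.

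\begin{proposition}\label{prop:loc}
\begin{enumerate}
\item There is $\Delta\in\mathcal K^\times$, independent of $\lambda$ and $a$, such that $e_{\wt z}[\ovl M(\lambda,a)]$ equals $\sgn(u)/\Delta$ if $\wt z=t_{u\lambda}$ with $u\in W$, and equals $0$ for all other $\wt z$.
\item If $a$ is congruent to a $3c$-generic element, then $\ovl M(\eta,a)\subseteq\ovl M(\eta+\kappa,a)$ as sets.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The generic fibre of $M(\lambda,a)$ is $\mathcal B_E$, with fixed points $z^{u\lambda}$. Its class is $\sum_u\sgn(u)\Delta^{-1}[z^{u\lambda}]$, where $\Delta$ is the product of the tangent weights at $z^\lambda$. Apply the specialization map \cite[\S20.3]{Ful98}. The section $z^{u\lambda}$ specializes to $v^{u\lambda}$.

(ii) A $d$-cycle $\sum n_{\wt z}Z_{\wt z}$ on $\Fl^a$ is determined by its equivariant multiplicities. Indeed, take $\wt z$ with $n_{\wt z}\neq0$ which is maximal for the closure order on cells. The multiplicity of the cycle at $\wt z$ is then $n_{\wt z}$ divided by a product of nonzero weights.

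A matrix $Av^\xi$ satisfies \eqref{eq:nabla} for $a$ if and only if $A$ does for $a+\xi$. So both sides of
\[
[\ovl M(\eta+\kappa,a)]=\sum_\xi m(\xi)\,[\ovl M(\eta,a+\xi)\,v^\xi]
\]
are $d$-cycles on $\Fl^a$. By (i) and the Weyl character formula they have the same equivariant multiplicities, so they are equal. All terms on the right are effective, and $m(0)>0$.
\end{proof}

There is an action of $\mathbb G_m$ which contracts $\cU(\wt z)$, as in \cite[\S3.3]{LLHLM23}. Rescale $v$ and $t$ by $r^N$, and then use the action of $\wh T$ to restore the form \eqref{eq:chart} and to conjugate $y$ by $r^{-\eta}$. This action preserves $\mathcal M(\lambda,a)$. It gives degree $N$ to $t$, and degree $Nk+i-l$ to the coefficient of $z^{-k}$ in $y_{il}$. All non-constant coordinates thus have positive degree.

\begin{proposition}\label{prop:domain}
If $\wt z\in\ovl M(\lambda,a)$, then the completed local ring of $M(\lambda,a)$ at $\wt z$ is a domain of dimension $d+1$.
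\end{proposition}

\begin{proof}
Let $\mathcal A$ be the coordinate ring of $\mathcal M(\lambda,a)\cap\cU(\wt z)$. It is generated over $\cO$ by finitely many elements of positive degree. By Lemma \ref{lem:cells}, $\dim\mathcal A/(\varpi,t)\leq d$. Choose homogeneous elements $f=(f_1,\dots,f_d)$ of a common degree $Nk>0$ such that $\mathcal A/(\varpi,t,f)$ is Artinian. By the graded Nakayama lemma, $\mathcal A$ is finite over $\cO[t,f]$.

Let $B$ be the coordinate ring of $M(\lambda,a)\cap\cU(\wt z)$, that is, $\mathcal A/(t+p)$ modulo its $\varpi$-power torsion. It is a domain, finite over the polynomial ring $\cO[f]$, and $\dim B[1/p]=d$. Hence $B$ is torsion-free over $\cO[f]$. As $B/(\varpi,f)$ is local, the ring in the statement is $\wh B=B\otimes_{\cO[f]}\cO[\![f]\!]$. It has dimension $d+1$.

The ring $B_1=\mathcal A/(t-1)$ is the coordinate ring of an open subscheme of $\mathcal B_\cO$. So it is $\cO$-flat, and $B_1/\varpi$ has no zero divisors. Its $p$-adic completion $B_1^\wedge$ therefore has no zero divisors either. Also $B_1$ is finite over $\cO[h]$, where $h$ is the image of $f$. The action of $(-p)^{1/N}\in\mathbb G_m(E)$ gives an isomorphism $B[1/p]\cong B_1[1/p]$ under which $f=(-p)^kh$. This substitution defines an injection $\cO[\![f]\!]\to E\langle h\rangle$, and hence a ring homomorphism
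\[
\wh B\longrightarrow B\otimes_{\cO[f]}E\langle h\rangle=B_1^\wedge[1/p].
\]
It suffices to show that this map is injective. Embed $B$ in a free module $\cO[f]^l$. By flatness of completion we get injections $\wh B\to\cO[\![f]\!]^l\to E\langle h\rangle^l$, and their composite factors through the map above.
\end{proof}

To compare different models, we move the point $\wt z$ to the origin. Define the closed subscheme
\[
Y(\lambda,a,\wt z)=\{y\in L^{--}:y\wt z\in\ovl M(\lambda,a)\}.
\]
The varieties $Z_{\wt x}$ are stable under $\wh T$ and under rescaling of $v$. So each irreducible component of $Y(\lambda,a,\wt z)$ is stable under conjugation by $\wh T$, and is a cone with vertex $1$. The completion of a positively graded domain is a domain. Hence $Y(\lambda,a,\wt z)$ and its completion at $1$ have the same irreducible components, with the same multiplicities.

\begin{lemma}\label{lem:test}
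There is a point $y_0\in Y(\eta,a,t_{\eta^-})$ with the following property. If $y_0\in Y(\eta,a_1,t_\xi)$ for some $a_1$ and some $\xi\in\eta+Q$, then $\xi=\eta^-$.
\end{lemma}

\begin{proof}
The point $v^{\eta^-}$ lies on $\ovl M(\eta,a)$, and its cell is maximal in \eqref{eq:adm}. So $Z_{t_{\eta^-}}$ is a component of $\ovl M(\eta,a)$.

Let $e\in\mathfrak{sp}_N(\FF)^\cJ$ be the sum of the simple root vectors. Let $g\in\Sp_N(\FF)^\cJ$ be the upper unipotent element with $gag^{-1}=a+e$. Then $g\in U_{t_{\eta^-}}$ and $\Ad(v^{\eta^-})\Theta(g)=v^{-1}e$. Hence $y_0=v^{\eta^-}gv^{-\eta^-}$ lies in $Y(\eta,a,t_{\eta^-})$.

In each embedding, $ga=(a+e)g$ gives $(a_l-a_i)g_{il}=e_{i,i+1}g_{i+1,l}$ for $i<l$. So $g_{1l}\neq0$, and the $(1,l)$ entry of $y_0$ has a pole of order $l-1$. Points of $\ovl M(\eta,a_1)$ are represented by matrices without poles. If $y_0v^\xi$ is such a point, then $\xi_{j,l}\geq l-1$ for all $j,l$. Since $\sum_l\xi_{j,l}=\sum_l(l-1)$, we get $\xi=\eta^-$.
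\end{proof}

\section{Kisin modules}\label{sec:kisin}

Here we quote the results on $\GL_N$ that we use, add a symplectic structure, and construct a map to the local model.

For $\fp\mid p$, let $G_{\fp,\infty}$ be the absolute Galois group of the field obtained from $F_\fp$ by adjoining compatible $p$-power roots of $-p$. Let $R$ be a complete Noetherian local $\cO$-algebra with residue field $\FF$. From now on $t=-p$, so $z=v+p$. For a tuple of matrices put $\varphi(D)=\pi^{-1}(D)(v^p)$. An invertible matrix $\Phi$ over the completion of $R(\!(v)\!)$ defines an \'etale $\varphi$-module $\cE(\Phi)$. The isomorphisms $\cE(\Phi_1)\to\cE(\Phi_2)$ are the invertible $D$ with $D\Phi_1=\Phi_2\varphi(D)$. Fontaine's anti-equivalence attaches to $\cE(\Phi)$ a representation $\mathbb V(\Phi)$ of the groups $G_{\fp,\infty}$. In rank one we have $\mathbb V(z)=\varepsilon$.

Fix a good pair $(s,\mu)$ and put
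\begin{equation}\label{eq:data}
\tau=\tau(s,\mu),\qquad\wt z=w^{-1}t_{\nu-\mu}s,\qquad a=s^{-1}(\mu+p\,\pi^{-1}a).
\end{equation}
The last equation has a unique solution $a\in Q\otimes\ZZ_p$, and $a\equiv s^{-1}\mu$ modulo $p$. A \textbf{$\wt z$-gauge matrix} over $R$ is a matrix
\[
A=h\,y\,\dot uz^\xi,
\]
where $h$ is constant, diagonal and invertible, $y\dot uz^\xi\in\cU(\wt z)(R)$, and $z^{2N}A^{\pm1}$ have entries in $R[v]$. We put $\Phi_A=A\dot s^{-1}v^\mu$. Let $R_{\GL}$ be the reduced $\cO$-flat quotient of the $\GL_N$-lifting ring of $\rhobar$ which parametrizes potentially crystalline lifts with Hodge--Tate weights $\lambda$ and inertial type $\tau$.

\begin{proposition}\label{prop:kisin}
\begin{enumerate}
\item Suppose that $R_{\GL}\neq0$. Then the universal lift over $R_{\GL}$ restricts to $\mathbb V(\Phi_A)$, for a $\wt z$-gauge matrix $A$ with $y\equiv1$ modulo the maximal ideal. At each point of $R_{\GL}$ over $\ovl E$, the elementary divisors of $A$ at $z=0$ are given by $\lambda$.
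\item If $A_1,A_2$ are $\wt z$-gauge matrices, every isomorphism $\cE(\Phi_{A_1})\to\cE(\Phi_{A_2})$ is a constant diagonal matrix.
\item Two lifts of $\rhobar$ which factor through $R_{\GL}$, and which agree on the groups $G_{\fp,\infty}$, are equal.
\item At each point of $R_{\GL}$ over $\ovl E$, the equation
\begin{equation}\label{eq:conn}
\cN=v\Phi_A'\Phi_A^{-1}+p\,\Phi_A\varphi(\cN)\Phi_A^{-1}
\end{equation}
has a solution which is meromorphic on $|v|<1$ and has at most a simple pole at $z=0$.
\item Let $\xi\in X$ be $p$-restricted. If $\rhobar$ has a potentially semistable lift with Hodge--Tate weights $\eta$ and type $\tau(1,\xi)$, then $\xi+\eta$ is $(\delta-c)$-generic.
\end{enumerate}
\end{proposition}

\begin{proof}
After a cyclotomic twist which makes the weights nonnegative, (i)--(iii) are proved in \cite{LLHLM23}. See Prop.~5.2.7 there for gauge bases, \S5.4 for the passage to \'etale $\varphi$-modules, \S5.5 for semisimple $\rhobar$, and Prop.~7.2.3 for the potentially crystalline locus. These results only require $\mu$ to be deep in its alcove. The shape is the element $\wt z$ of \eqref{eq:data}, because a generic lowest alcove presentation of $\rhobar$ is determined by the sums $\sum_i\nu_{j,i}$.

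In (iv), $-\cN$ is the matrix of Kisin's connection over the derivation $v\,d/dv$; see \cite[\S\S1.2--1.3]{Kis06} and \cite[\S7.1]{LLHLM23}. Equation \eqref{eq:conn} is the relation $\nabla\varphi=p\varphi\nabla$. Part (v) is due to Enns \cite[Prop.~7, Thm.~8]{Enn19}.
\end{proof}

\begin{lemma}\label{lem:symp}
Let $\rho$ be a lift of $\rhobar$ over $R$ which factors through $R_{\GL}$ and takes values in $\GSp_N$, with multiplier $\varepsilon^{N-1}$. Then the basis in Proposition \ref{prop:kisin}(i) can be chosen so that the induced pairing on $\cE(\Phi_A)$ has matrix $J$. In that case $A$ is a symplectic similitude with factor $z^{N-1}$, and $h\in T_0(R)$. Such a basis is unique up to $T_0(R)$, and changing it conjugates $y$ by an element of $T_0(R)$.
\end{lemma}

\begin{proof}
The involution $A\mapsto A^\dagger=z^{N-1}J^{-1}\,{}^tA^{-1}J$ preserves the set of $\wt z$-gauge matrices, and $\dot s^{-1}v^\mu$ is symplectic. The pairing on $\rho$ therefore gives an isomorphism $\cE(\Phi_A)\to\cE(\Phi_{A^\dagger})$. By Proposition \ref{prop:kisin}(ii), the matrix of the pairing is constant and antidiagonal. It is also alternating, so rescaling the basis turns it into $J$. The other assertions follow at once.
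\end{proof}

Modulo $\varpi$, the matrix $\Phi_A$ has the form $hy\dot w^{-1}v^\nu$, up to signs which we absorb into $h$ and $y$. This form does not depend on $\tau$. Comparing different types inside one family of \'etale $\varphi$-modules is the device used for $\GL_2$ in \cite{Le19,BHHMS23,Wan22}. The next lemma is a variant of the results of \cite[\S5.4]{LLHLM23}.

\begin{lemma}\label{lem:modp}
Suppose that $\varpi R=0$. For $i=1,2$, let $h_i\in T_0(R)$, and let $y_i\in L^{--}(R)$ be symplectic, with poles of order at most $c$. If the modules $\cE(h_iy_i\dot w^{-1}v^\nu)$ are isometric, then $y_1$ and $y_2$ are conjugate under $T_0(R)$.
\end{lemma}

\begin{proof}
Put $A_i=h_iy_i$. An isometry is a symplectic $D$ with $DA_1=A_2\Ad(\dot w^{-1}v^\nu)\varphi(D)$. Suppose that, over some Artinian quotient of $R$, the largest pole order of $D$ is $k\geq1$. The equation gives $pk\leq k+2c+\|\nu\|<k+p-1$, which is impossible. So $D$ has no pole. Then $\Ad(v^\nu)\varphi(D)$ has poles of order at most $2c<\delta$, which forces $D\in\cI(R)$.

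It follows that $\Ad(\dot w^{-1}v^\nu)\varphi(D)=D_1h$, with $h\in T_0(R)$ and $D_1\equiv1$ modulo $v^\delta$. Since $A_2D_1A_2^{-1}\in\cI(R)$, the matrices $y_1$ and $h^{-1}y_2h$ define the same point of the affine flag variety. Both lie in $L^{--}(R)$, so they are equal.
\end{proof}

The monodromy condition agrees with \eqref{eq:nabla} only approximately. We remove the error by solving a differential equation.

\begin{proposition}\label{prop:straight}
In the situation of Lemma \ref{lem:symp}, suppose that $R$ is reduced and $\cO$-flat. Then there is $\Xi\in\Sp_N(R[\![z]\!])^\cJ$, with $\Xi\equiv1$ modulo $p$, such that $A\Xi$ defines an $R$-point of $M(\lambda,a)$.
\end{proposition}

\begin{proof}
Equation \eqref{eq:conn} reads
\begin{equation}\label{eq:NP}
\cN=vA'A^{-1}+APA^{-1},\qquad P=\Ad(\dot s^{-1})\big(\mu+p\Ad(v^\mu)\varphi(\cN)\big).
\end{equation}
Put $x=v/p$. The matrices $A^{\pm1}$ have entries in $p^{-c}R[\![x]\!]$ and are upper triangular modulo $x$. Let $\mathcal S$ be the set of $\cN\in p^{-2c}\mathfrak{gsp}_N(R[\![x]\!])^\cJ$ which are upper triangular modulo $x$, with diagonal $a$. For $\cN\in\mathcal S$, the $(i,l)$ entry of $p\Ad(v^\mu)\varphi(\cN-a)$ is a sum of terms in
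\[
p^{1-2c}R\cdot(px)^{\mu_i-\mu_l}(p^{p-1}x^p)^k,
\]
where $k\geq0$ if $i<l$, and $k\geq1$ otherwise. Since $\mu\in C_{10c}$, we obtain
\begin{equation}\label{eq:est}
P\in a+p^{8c}x\M_N(R\langle x\rangle)^\cJ .
\end{equation}
So the right side of \eqref{eq:NP} defines a map $\mathcal S\to\mathcal S$. This map is an $x$-adic contraction, so it has a fixed point $\cN$.

At a point over $\ovl E$, this $\cN$ is the only solution of \eqref{eq:conn} in Laurent series. Indeed, the difference $D$ of two solutions satisfies $D=p\Ad(A\dot s^{-1}v^\mu)\varphi(D)$. Comparing pole orders as in Lemma \ref{lem:modp} shows that $D$ has no pole and is upper triangular modulo $v$. The diagonal $D_0$ of its constant term satisfies $D_0=ps^{-1}\pi^{-1}D_0$, so $D_0=0$. Then $D=0$ by contraction. By Proposition \ref{prop:kisin}(iv) and \eqref{eq:est}, the matrix $vA'A^{-1}+APA^{-1}$ therefore has at most a simple pole at $z=0$, at every such point. This remains true if we replace $P$ by its trace-free part $P_0\in\mathfrak{sp}_N$, which also satisfies \eqref{eq:est}.

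Expand $P_0$ in powers of $x+1=z/p$. Let $\Xi_0$ be the solution over $R[1/p][\![z]\!]$ of
\[
v\,\Xi_0'=P_0\Xi_0-\Xi_0a,\qquad\Xi_0|_{z=0}=1 .
\]
It is symplectic, by uniqueness. Solving term by term and using \eqref{eq:est}, we see that the coefficient of $(z/p)^k$ in $\Xi_0$ is divisible by $p^{8c}$ for $0<k<p$. So, modulo $z^{2c+1}$, the matrix $\Xi_0$ has coefficients in $R$ and is congruent to $1$ modulo $p$. Truncating its Cayley transform gives $\Xi\in\Sp_N(R[\![z]\!])^\cJ$ with $\Xi\equiv1$ modulo $p$ and $\Xi\equiv\Xi_0$ modulo $z^{2c+1}$.

As $R$ is reduced and $\cO$-flat, it is enough to show that $A\Xi$ lies in $M(\lambda,a)$ at each point over $\ovl E$. There, $A\Xi$ and $A\Xi_0$ define the same point of the affine Grassmannian. The matrix $A_1=A\Xi_0(1-z/p)^a$ satisfies
\[
vA_1'A_1^{-1}=vA'A^{-1}+AP_0A^{-1}.
\]
So the lattice spanned by the rows of $A_1$ is stable under $z\,d/dz$, and is therefore graded. Its elementary divisors are given by $\lambda$. Hence $A_1$ defines the same point as $z^\lambda g$ for some $g\in\wh G(\ovl E)$, as required.
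\end{proof}

\section{Galois deformation rings}\label{sec:def}

We now identify the symplectic deformation rings with completions of the local models.

Let $R_p$ be the completed tensor product, over $\fp\mid p$, of the rings which parametrize $\GSp_N$-valued lifts of $\rbar|_{G_{F_\fp}}$ with multiplier $\varepsilon^{N-1}$. For a good pair $(s,\mu)$, let $R^{\lambda}_{s,\mu}$ be the reduced $\cO$-flat quotient which parametrizes potentially crystalline lifts with weights $\lambda$ and type $\tau(s,\mu)$. If it is nonzero, it has dimension $1+b+d$ by \cite[Thm.~A]{BG19}. With $\wt z$ and $a$ as in \eqref{eq:data}, put $Y^\lambda_{s,\mu}=Y(\lambda,a,\wt z)$.

\begin{theorem}\label{thm:def}
Let $(s,\mu)$ be good, and suppose that $R^\lambda_{s,\mu}\neq0$. Then $\wt z\in\ovl M(\lambda,a)$, and
\[
R^\lambda_{s,\mu}[\![X_1,\dots,X_{n|\cJ|}]\!]\cong\wh\cO_{M(\lambda,a),\wt z}[\![Y_1,\dots,Y_{n|\cJ|+b}]\!].
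\]
In particular, $R^\lambda_{s,\mu}$ is a domain and $s^{-1}t_{\nu-\mu}w\in\Adm(\lambda)$.
\end{theorem}

\begin{proof}
Write $R=R^\lambda_{s,\mu}$. Choose a basis as in Lemma \ref{lem:symp}, and rescale it by the universal element of $T_0$ over $R_1=R\,\wh\otimes\,\wh\cO_{T_0,1}$. Let $A=hy\dot uz^\xi$ be the resulting matrix over $R_1$. Proposition \ref{prop:straight} shows that $\wt z\in\ovl M(\lambda,a)$, and gives a local homomorphism $\wh\cO_{M(\lambda,a),\wt z}\to R_1$. Modulo $p$, it sends the coordinates of the chart to the coefficients of $y$.

Let $R_2$ be the largest quotient of $R_1/\varpi$ over which $y=1$ and $h$ equals its value at the closed point. Over $R_2$ the $\varphi$-module and its pairing are constant. So we get an isometry from $\rhobar\otimes R_2$ to the universal lift, equivariant for the groups $G_{\fp,\infty}$. It is an element $\gamma\in\Sp_N(R_2)^{S_p}$ which reduces to $1$. Over the quotient of $R_2$ where $\gamma=1$, the lift is constant by Proposition \ref{prop:kisin}(iii). The basis of the $\varphi$-module is also constant there, so the universal element of $T_0$ is trivial. This quotient is thus $\FF$.

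Sending the variables $Y_i$ to lifts of the $n|\cJ|$ coordinates of $h$ and the $b$ coordinates of $\gamma$ therefore gives a surjection
\[
\wh\cO_{M(\lambda,a),\wt z}[\![Y_1,\dots,Y_{n|\cJ|+b}]\!]\longrightarrow R_1 .
\]
The source is a domain by Proposition \ref{prop:domain}, and the two rings have the same dimension. So the map is an isomorphism. The last assertion follows from \eqref{eq:adm}.
\end{proof}

Let $\mathcal C$ be the set of primes of $R_p$ which are minimal primes of $R^\lambda_{s,\mu}/\varpi$, for some $\lambda\in\{\eta,\eta+\kappa\}$ and some good $(s,\mu)$.

\begin{corollary}\label{cor:flat}
There is a map $\fP\mapsto\fP^\flat$ from $\mathcal C$ to the set of $\wh T$-stable $d$-dimensional closed subvarieties of $L^{--}$ with the following property. Whenever $R^\lambda_{s,\mu}\neq0$, it takes the cycle of $R^\lambda_{s,\mu}/\varpi$ to $[Y^\lambda_{s,\mu}]$.
\end{corollary}

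\begin{proof}
Let $\fP$ be a minimal prime of $R^\lambda_{s,\mu}/\varpi$. Lemma \ref{lem:symp} gives $y\in L^{--}(R_p/\fP)$. Let $\fP^\flat$ be the smallest $\wh T$-stable closed subscheme through which $y$ factors. By Lemma \ref{lem:modp}, it is independent of the basis and of $\lambda,s,\mu$.

By Theorem \ref{thm:def} and the remarks before Lemma \ref{lem:test}, the minimal primes of $R^\lambda_{s,\mu}/\varpi$ correspond to the components of $Y^\lambda_{s,\mu}$, with the same multiplicities. The component attached to $\fP$ is $\wh T$-stable. It is the schematic image of the matrix $y$ over $R_1/\fP R_1$, which is a $T_0$-conjugate of the matrix $y$ over $R_p/\fP$. So this component is $\fP^\flat$.
\end{proof}

\section{A non-vanishing criterion}\label{sec:crit}

The following result concerns only the finite group $\Gamma$. Let $K_0$ be the Grothendieck group of its representations over $\FF$.

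\begin{theorem}\label{thm:crit}
Let $\ell:K_0\to\mathcal K$ be a nonzero homomorphism. Assume that:
\begin{enumerate}
\item $\ell$ vanishes on the Serre weights which are not $11c$-generic;
\item $\ell(\ovl{R_s(\mu)})=0$ for every good pair $(s,\mu)$ outside $\{w\}\times(\nu-W\eta)$.
\end{enumerate}
Then $\ell(\sigma)\neq0$ for all $\sigma\in W^?(\rhobar)$.
\end{theorem}

\begin{proof}
We first determine $\ell$ on the good pairs. In the group ring $\mathcal K[X]$, put
\[
f_s=\sum_{\mu\in C_{10c}\cap Q}\ell(\ovl{R_s(\mu)})\,e^\mu,\qquad
g_{\wt x,\xi}=\sum_{\omega\in C_{11c}\cap(\xi+Q)}\ell(F_{\wt x,\omega})\,e^\omega .
\]
By Proposition \ref{prop:rep}(ii) and assumption (i),
\[
f_s=\sum_{(\wt x,\xi)\in\mathcal D}e^{-s\xi}g_{\wt x,\xi}.
\]
Hence $f_s-f_{s_\alpha s}$ is divisible by $1-e^\alpha$, for every root $\alpha$ of $\mathbf G$. By assumption (ii), $f_{s_\alpha w}=0$. The elements $1-e^\alpha$ with $\alpha>0$ are pairwise coprime, so $f_w$ is divisible by
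\[
\prod_{\alpha>0}(1-e^\alpha)=\sum_{u\in W}\sgn(u)e^{\eta-u\eta}.
\]
By (ii) again, $f_w$ is supported on $\nu-W\eta$. Newton polytopes add under multiplication, so the quotient is $\beta e^{\nu-\eta}$ for some $\beta\in\mathcal K$. Thus
\begin{equation}\label{eq:signs}
\ell(\ovl{R_w(\nu-u\eta)})=\beta\sgn(u)\qquad\text{for all }u\in W.
\end{equation}

Next we give a formula for $\ell$. Consider the virtual character
\[
\psi=\sum_u\sgn(u)\,\theta_{w,\nu-u\eta}=\theta_{w,\nu-\eta}\prod_{\alpha>0}(1-\theta_{w,\alpha})
\]
of $T_w(\FF_p)$. Since this group has order prime to $p$, the rule $\ell_0(V)=\langle V|_{T_w(\FF_p)},\psi\rangle$ defines a homomorphism $\ell_0:K_0\to\ZZ$. The function $\psi$ vanishes on the non-regular elements. So the character formula \cite[Thm.~4.2]{DL76} gives
\[
\Ind_{T_w(\FF_p)}^{\mathbf G(\FF_p)}\psi=\pm\sum_u\sgn(u)R_w(\nu-u\eta).
\]
By Frobenius reciprocity and orthogonality, $\ell_0$ takes the value $\pm\sgn(u)$ on $\ovl{R_w(\nu-u\eta)}$, with a sign independent of $u$. It vanishes on all other Deligne--Lusztig characters. The form $\ell$ also vanishes on those, by (i), (ii) and Proposition \ref{prop:rep}(iii). The reductions of the Deligne--Lusztig characters span $K_0\otimes\QQ$, because the characteristic function of a semisimple class is uniform \cite[Prop.~7.5]{DL76}. With \eqref{eq:signs}, we conclude that $\ell=\pm\beta\ell_0$. In particular $\beta\neq0$.

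Finally, let $F(\lambda)\in W^?(\rhobar)$. The Weyl character formula and Proposition \ref{prop:rep}(v) give
\begin{equation}\label{eq:ell0}
\ell_0(F(\lambda))=\sum_{(u,\lambda')}\sgn(u)\,a_{\lambda',\lambda},
\end{equation}
where the sum is over the pairs $(u,\lambda')$ which occur in \eqref{eq:W?}. There is at least one such pair. Suppose that $(u_1,\lambda_1')$ and $(u_2,\lambda_2')$ are two of them, and write
\[
u_i(\lambda_i'+\eta)=p\zeta_i+(\nu-w\pi\zeta_i),\qquad\zeta_i\in X .
\]
The left sides have norm at most $(N-1)p$. So $\|\zeta_i\|\leq c$, and $\nu-w\pi\zeta_i\in C_0$. The left sides lie in one orbit of $pQ\rtimes W$. Applying $\simil$ gives $\zeta_1-\zeta_2\in Q$. Therefore the two elements $\nu-w\pi\zeta_i$ also lie in one orbit of $pQ\rtimes W$. They belong to the same open alcove, so they are equal. Hence $\zeta_1=\zeta_2$, and the two pairs coincide. The sum \eqref{eq:ell0} thus has exactly one term, and this term is nonzero.
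\end{proof}

\section{Global applications}\label{sec:global}

We return to the setting of the introduction and assume hypotheses (i)--(iii). After constructing a patching functor, we prove the two inclusions in Theorem \ref{thm:intro}.

Let $S\supseteq S_p$ be a finite set of finite places, outside which $U^p$ is a product of hyperspecial subgroups and $\rbar$ is unramified. Since $[F(\zeta_p):F]=p-1>2n+1$, the group $G(F)$ has no element of order $p$. So $S(U^p,-)$ is exact for every $U^p$. Since $-1$ belongs to the Weyl group of $\SO_{2n+1}$, the representations $V(\xi)$ and $R_s(\mu)$ of $K$ are self-dual, and so are the corresponding inertial types.

\begin{proposition}\label{prop:galois}
Let $\Pi$ be an automorphic representation of $G(\mathbb A_F)$ with $\Pi_\infty$ of highest weight $\xi$, whose Hecke eigenvalues at almost all places lift those of $\fm$. Then $\rbar$ has a $\GSp_N$-valued lift $r_\Pi$ with multiplier $\varepsilon^{N-1}$ and with the following properties.
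\begin{enumerate}
\item It is de Rham above $p$, with Hodge--Tate weights $\xi+\eta$.
\item At each finite place $\fq$, its Frobenius-semisimple Weil--Deligne representation is the parameter of $\Pi_\fq$ twisted by $|\cdot|^{(N-1)/2}$.
\item Suppose that $(s,\mu)$ is good or that $s=1$. If $\Pi_p|_K$ contains an irreducible constituent of $R_s(\mu)$, then $r_\Pi$ has inertial type $\tau(s,\mu)$ above $p$. If moreover $(s,\mu)$ is good, then $r_\Pi$ is potentially crystalline there.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Art13,Tai19,Ish24}, $\Pi$ has an Arthur parameter. Its cuspidal constituents are self-dual, and regular algebraic up to twist, so they have associated Galois representations. As $\rbar$ is irreducible, the parameter is a single cuspidal representation of $\GL_N$. It is therefore generic, and the local components of $\Pi$ lie in the corresponding $L$-packets. Now (i) and (ii) follow from \cite[Thm.~2.1.1]{BLGGT14} and \cite{Car12,Car14}. The self-duality of $r_\Pi$ is alternating because that of $\rbar$ is.

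The first assertion of (iii) follows from (ii) and from Lanard's description of the parameters of depth zero representations on inertia \cite[Introduction]{Lan18}. For a good pair, $\tau(s,\mu)$ is a sum of distinct characters, so the monodromy operator is zero.
\end{proof}

\begin{proposition}\label{prop:patch}
There are a power series ring $R_p[\![\underline x]\!]$ over $R_p$ and an exact $\cO$-linear functor $M_\infty$, from finite $\cO$-modules with a continuous action of $K$ to finite $R_p[\![\underline x]\!]$-modules, such that:
\begin{enumerate}
\item $M_\infty(\sigma)\neq0$ if and only if $S(U^p,\sigma)_\fm\neq0$;
\item if $(s,\mu)$ is good, $\xi\in\{0,\kappa\}$ and $L$ is a $K$-stable lattice in $R_s(\mu)\otimes V(\xi)$, then $M_\infty(L)$ is zero or a maximal Cohen--Macaulay module over $R^{\eta+\xi}_{s,\mu}[\![\underline x]\!]$.
\end{enumerate}
\end{proposition}

\begin{proof}
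We use the Taylor--Wiles--Kisin construction, in the functorial form of \cite[\S2]{CEG16} and \cite[\S9]{Sch18}. We verify its inputs for $G$. Put $\fg=\mathfrak{sp}_N(\FF)$.

\emph{Taylor--Wiles places.} Since $p>2N+2$, hypothesis (i) implies that $H^1(H,\FF)$, $H^0(H,\fg)$ and $H^1(H,\fg)$ vanish \cite[Appendix]{Tho12}. So a nonzero class in $H^1(G_{F,S},\fg(1))$ remains nonzero over the field cut out by $\rbar$ and $\zeta_{p^k}$. Its values there span a nonzero $H$-submodule of $\fg$. By hypothesis (ii) and the Chebotarev theorem, the class is nonzero at infinitely many places $\fq$ of norm $1$ modulo $p^k$ at which $\rbar(\mathrm{Frob}_\fq)$ has distinct eigenvalues. Fix $q\geq\max(d,\dim H^1(G_{F,S},\fg(1)))$. For each $k$ we can then choose a set $\Sigma_k$ of $q$ such places which detects all of $H^1(G_{F,S},\fg(1))$.

Let $R_k$ be the ring of deformations of $\rbar$ with multiplier $\varepsilon^{N-1}$ which are unramified outside $S\cup\Sigma_k$. Let $R_k^\square$ be its version with framings at $S$. It is a power series ring over $R_k$ in $|S|\dim\fg$ variables. We have $h^1(F_\fq,\fg)-h^0(F_\fq,\fg)=n$ for $\fq\in\Sigma_k$. At a real place, $h^0=n^2$, because the multiplier is odd. By the Greenberg--Wiles formula, $R_k^\square$ is generated by $nq-d$ elements over the completed tensor product of the local lifting rings at $S$.

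\emph{The modules.} Let $\fq\in\Sigma_k$, and order the eigenvalues of $\rbar(\mathrm{Frob}_\fq)$ compatibly with the pairing. Every deformation at $\fq$ is conjugate into the diagonal torus. This makes $R_k$ an algebra over $\cO[\Delta_k]$, where $\Delta_k$ is the $p$-part of $\prod_{\fq\in\Sigma_k}((\cO_F/\fq)^\times)^n$. Let $U_0\subseteq U^p$ be the subgroup of Iwahori level at $\Sigma_k$, and let $U_1$ be the kernel of $U_0\to\Delta_k$.

The unramified Hecke algebras of levels $U_1K'$, for $K'$ open in $K$, are reduced and $\cO$-flat. By Proposition \ref{prop:galois} and the absolute irreducibility of $\rbar$, their localizations at $\fm$ receive compatible maps from $R_k$. Thus $R_k$ acts functorially on $S(U_1,\sigma)_\fm$. Let $S_k(\sigma)$ be the direct summand on which the Hecke operators of the diagonal torus at $\Sigma_k$ have the residual eigenvalues given by the chosen orderings.

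If $\Pi$ contributes to these spaces, then $\Pi_\fq$ is a subquotient of a tame principal series. The inducing character gives the semisimplification of its parameter \cite{Mou17}, and the Weyl conjugates of this character have distinct reductions. Hence the action of $\Delta_k$ on $S_k(\sigma)$ through $R_k$ is the natural one. Since stabilizers have order prime to $p$, the module $S_k(L)$ is free over $\cO[\Delta_k]$ when $L$ is $\cO$-free. For the same reason, the $\Delta_k$-coinvariants of $S_k(\sigma)$ are the corresponding summand at level $U_0$.

Modulo $\varpi$, the Iwahori--Hecke algebra at $\fq$ is the group algebra of the extended affine Weyl group. The finite Weyl group has order prime to $p$, and it permutes the residual eigenvalue systems freely. So projection identifies $S(U^p,\sigma)_\fm$ with this summand, as in \cite[\S5]{KT17}.

\emph{Patching.} Let $R^p$ be the power series ring in $nq-d$ variables over the completed tensor product of the reduced $\cO$-flat lifting rings at $S\setminus S_p$. Each of these lifting rings has relative dimension $\dim\fg$ \cite[Thm.~A]{BG19}. Let $S_\infty$ be a power series ring over $\cO$ in $nq+|S|\dim\fg$ variables. Patching the modules $S_k(\sigma)\otimes_{R_k}R_k^\square$ gives a map $S_\infty\to R_p\wh\otimes R^p$ and an exact functor $M_\infty$ to $R_p\wh\otimes R^p$-modules which are finite over $S_\infty$. The quotient of $M_\infty(\sigma)$ by the augmentation ideal of $S_\infty$ is $S(U^p,\sigma)_\fm$, which gives (i). Moreover $M_\infty(L)$ is free over $S_\infty$ when $L$ is $\cO$-free.

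Choose a finite injection $\cO[\![\underline x]\!]\to R^p$. For $L$ as in (ii), Proposition \ref{prop:galois} shows that $M_\infty(L)$ is a finite module over $R^{\eta+\xi}_{s,\mu}[\![\underline x]\!]$. If it is nonzero, its depth is at least
\[
\dim S_\infty=(1+b+d)+(|S|-|S_p|)\dim\fg+(nq-d)=\dim R^{\eta+\xi}_{s,\mu}[\![\underline x]\!].
\]
This proves (ii).
\end{proof}

The upper bound is obtained by the method of \cite{Enn19} and \cite{LLHLM23}.

\begin{proposition}\label{prop:elim}
We have $W(\rbar,U^p)\subseteq W^?(\rhobar)$. Moreover, for each $\sigma\in W(\rbar,U^p)$ and each $s\in W$, there is a good pair $(s,\mu_s)$ such that $\sigma$ occurs in $\ovl{R_s(\mu_s)}$ and $s^{-1}t_{\nu-\mu_s}w\in\Adm(\eta)$.
\end{proposition}

\begin{proof}
Let $\sigma=F(\lambda)\in W(\rbar,U^p)$. It occurs in the reduction of the principal series $R_1(\lambda)$. By Propositions \ref{prop:galois}(iii) and \ref{prop:kisin}(v), $\sigma$ is $(\delta-c)$-generic. Write $\sigma=F_{\wt x,\omega}$ as in \eqref{eq:pres}, with $\wt x=t_\xi u$, and put $\mu_s=\omega-s\wt x^{-1}(\eta)$. The pair $(s,\mu_s)$ is good, and $\sigma$ occurs in $\ovl{R_s(\mu_s)}$ by Proposition \ref{prop:rep}(ii). So $R^\eta_{s,\mu_s}\neq0$ by Proposition \ref{prop:patch}. Theorem \ref{thm:def} then gives
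\[
s^{-1}t_{\nu-\mu_s}w=\wt x^{-1}t_\eta\cdot us^{-1}t_{\nu-\omega}w\in\Adm(\eta).
\]
Choose $s$ such that $\wt y=us^{-1}t_{\nu-\omega}w$ lies in $\wt W^+$. By Proposition \ref{prop:rep}(iv), the dominant weight $\lambda'=\pi^{-1}(\wt y)\cdot(\omega-\eta)$ satisfies $\lambda'\uparrow\lambda$. Put $\zeta=\pi^{-1}w^{-1}(\nu-\omega)$. Then $\lambda'+\eta$ is $W$-conjugate to $p\zeta+\omega=\nu+(p-w\pi)\zeta$. So $\sigma\in W^?(\rhobar)$ by \eqref{eq:W?}.
\end{proof}

\begin{theorem}\label{thm:main}
If $W(\rbar,U^p)$ is nonempty, then $W(\rbar,U^p)=W^?(\rhobar)$.
\end{theorem}

\begin{proof}
Using Corollary \ref{cor:flat}, we attach to each representation $\sigma$ of $K$ of finite length the effective cycle
\[
Z(\sigma)=\sum_{\fP\in\mathcal C}\operatorname{length}\big(M_\infty(\sigma)_{\fP[\![\underline x]\!]}\big)\,[\fP^\flat]
\]
on $L^{--}$. The lengths are finite, because each modular Serre weight occurs in $\ovl{R_s(\mu)}$ for a good pair. Since $M_\infty$ is exact, $Z$ is a homomorphism on $K_0$.

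Let $L$ be as in Proposition \ref{prop:patch}(ii). If $M_\infty(L)\neq0$, it is a maximal Cohen--Macaulay module over a domain, by Theorem \ref{thm:def}. It then has a positive rank, which we denote by $\rk(s,\mu,\xi)$. Otherwise we put $\rk(s,\mu,\xi)=0$. The cycle of $M_\infty(L)/\varpi$ is the rank times the cycle of the ring modulo $\varpi$. So
\begin{equation}\label{eq:Z}
Z\big(\ovl{R_s(\mu)\otimes V(\xi)}\big)=\rk(s,\mu,\xi)\,[Y^{\eta+\xi}_{s,\mu}].
\end{equation}
Put $\mu_0=\nu-w\eta^-$. For the pair $(w,\mu_0+\xi)$, the element $\wt z$ of \eqref{eq:data} is $t_{\eta^--w^{-1}\xi}$.

\medskip\noindent\emph{Claim.} We have $\rk(w,\mu_0,0)>0$.

\medskip
Apply Proposition \ref{prop:elim} to some $\sigma\in W(\rbar,U^p)$, with $s=w$. Then $\sigma$ occurs in $\ovl{R_w(\mu_w)}$, and $\nu-\mu_w\in\Conv(W\eta)$. Hence $\mu_w-\mu_0\in Q\cap\Conv(W\kappa)$, so $m(\mu_w-\mu_0)>0$. By Proposition \ref{prop:rep}(i), $\sigma$ occurs in $\ovl{R_w(\mu_0)\otimes V(\kappa)}$, and so $\rk(w,\mu_0,\kappa)>0$. The same proposition and \eqref{eq:Z} give
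\[
\rk(w,\mu_0,\kappa)\,[Y^{\eta+\kappa}_{w,\mu_0}]=\sum_\xi m(\xi)\rk(w,\mu_0+\xi,0)\,[Y^\eta_{w,\mu_0+\xi}].
\]
Let $y_0\in Y^\eta_{w,\mu_0}$ be the point of Lemma \ref{lem:test}. By Proposition \ref{prop:loc}(ii), it lies on the support of the left side. By Lemma \ref{lem:test}, it lies on no term on the right with $\xi\neq0$. So the term with $\xi=0$ is nonzero, which proves the Claim.

\medskip
Now define $\ell=e_1\circ Z:K_0\to\mathcal K$, where $e_1$ is the equivariant multiplicity at $1\in L^{--}$ for the conjugation action of $\wh T$. Right translation by $\wt z$ identifies $Y^\eta_{s,\mu}$ with an open subscheme of $\ovl M(\eta,a)$. This identification is equivariant up to an automorphism of $\wh T$. By Proposition \ref{prop:loc}(i), $e_1[Y^\eta_{s,\mu}]$ is therefore nonzero exactly when $w^{-1}t_{\nu-\mu}s\in t_{W\eta}$, that is, when $s=w$ and $\mu\in\nu-W\eta$.

With \eqref{eq:Z}, this shows that $\ell$ satisfies assumption (ii) of Theorem \ref{thm:crit}. It satisfies assumption (i) by Proposition \ref{prop:elim}. By the Claim, $\ell(\ovl{R_w(\mu_0)})\neq0$. Theorem \ref{thm:crit} now gives $\ell(\sigma)\neq0$ for every $\sigma\in W^?(\rhobar)$. In particular $M_\infty(\sigma)\neq0$, so $\sigma\in W(\rbar,U^p)$. The opposite inclusion is Proposition \ref{prop:elim}.
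\end{proof}

\end{document}
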